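\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\sh}[1]{\langle #1\rangle}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
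\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gl}{gl.dim}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\CM}{\mathsf{CM}}
\DeclareMathOperator{\refl}{\mathsf{ref}}
\DeclareMathOperator{\add}{\mathsf{add}}
\DeclareMathOperator{\NCCR}{\mathsf{NCCR}}

\begin{document}
\title[NCCRs and canonical covers in arbitrary characteristic]{Noncommutative crepant resolutions and canonical covers in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a noetherian normal domain with a canonical module, not necessarily containing a field. We show that a noncommutative crepant resolution (NCCR) forces $R$ to be Cohen--Macaulay and log terminal, with Gorenstein canonical covers. Moreover $R$ has an NCCR exactly when it is $\Q$-Gorenstein and its $\Z$-graded canonical cover has a gradable NCCR. This frees a theorem of Dao--Iyama--Takahashi--Wemyss from its characteristic zero, Cohen--Macaulay and $\Q$-Calabi--Yau hypotheses. The change of cover is necessary: the statement for finite covers fails in every positive characteristic. We give two applications. In characteristic zero, a normal variety with a noncommutative resolution has rational singularities. In any characteristic, a complete normal surface singularity is CM-finite if and only if it is log terminal.
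\end{abstract}
\maketitle

\section{Introduction}

A $\Q$-Gorenstein singularity is usually studied through its canonical cover. In characteristic zero this cover is \'etale in codimension one, and Dao, Iyama, Takahashi and Wemyss \cite{DITW} showed that Van den Bergh's noncommutative crepant resolutions \cite{V} pass along it in both directions. It is also known in characteristic zero that a variety with such a resolution is log terminal \cite{SV,IY,DITW}.

Positive characteristic is less favourable. The cover may be inseparable, it need not be canonical even for a log terminal surface \cite{Ka}, and log terminal singularities need not be Cohen--Macaulay \cite{Tot}. Later work on quotients either keeps the order of the group invertible \cite{H}, or starts from a regular ring \cite{LY}. This paper determines which parts of the main theorem of \cite{DITW} hold in all characteristics, and repairs the part that does not.

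\subsection{Summary of Results}
Throughout, $R$ is a noetherian normal domain. We denote by $\refl R$ and $\CM R$ the categories of finitely generated reflexive and maximal Cohen--Macaulay (CM) modules. Let $0\ne M\in\refl R$ and $\Lambda=\End_R(M)$. Then $M$ gives a \emph{noncommutative resolution} (NCR) if $\gl\Lambda_\pp<\infty$ for all primes $\pp$. It gives a \emph{noncommutative crepant resolution} (NCCR) if $\Lambda\in\CM R$ and $\gl\Lambda_\pp=\dim R_\pp$ for all $\pp$. The categories $\add M$ arising from NCCRs form a set $\NCCR R$. Over a $\Z$-graded ring, those arising from gradable modules form a subset, denoted $\NCCR_\Z$.

Suppose that $R$ has a canonical module $\omega_R$, with reflexive powers $\omega_R^i$. It is \emph{$\Q$-Gorenstein} if $\omega_R^n$ is invertible for some $n>0$, and \emph{$\Q$-Calabi--Yau} ($\Q$-CY) if $\omega_R^n\cong R$ for some $n>0$. In each case the least such $n$ is the \emph{index}. We call
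\[
\wt S=\bigoplus_{i\in\Z}\omega_R^i
\]
the \emph{$\Z$-graded canonical cover}. If $R$ is $\Q$-CY of index $n$, its (finite) \emph{canonical covers} are the $\Z_n$-graded rings $S=\wt S/(\tau-1)$, where $\tau$ is a generator of $\omega_R^n$.

In \cite[Theorem 1.1]{DITW}, $R$ is CM and contains a field of characteristic zero. That theorem says that if $R$ has an NCCR, then $R$ is $\Q$-Gorenstein and its Zariski local canonical covers are Gorenstein and have gradable NCCRs. It gives a converse, and a bijection, when $R$ is $\Q$-CY. Our main result needs none of these three hypotheses.

\begin{theorem}[Theorems \ref{necessary} and \ref{bijection}]\label{main}
Let $R$ be a noetherian normal domain with a canonical module.
\begin{enumerate}
\item Suppose that $R$ has an NCCR.
\begin{enumerate}
\item $R$ is $\Q$-Gorenstein and log terminal.
\item $\omega_R^i\in\CM R$ for all $i\in\Z$. In particular $R$ is CM, and $\wt S$ and all Zariski local canonical covers of $R$ are Gorenstein.
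\end{enumerate}
\item $R$ has an NCCR if and only if $R$ is $\Q$-Gorenstein and some gradable module gives an NCCR of $\wt S$. For $\Q$-Gorenstein $R$ there is a bijection
\[
\NCCR R\simeq\NCCR_\Z\wt S.
\]
\end{enumerate}
\end{theorem}

For CM rings, the $\Q$-Gorenstein property is proved in every characteristic in \cite[Theorem 3.5]{DITW}, and so is the Gorenstein property of the finite covers when $\rk M$ is invertible in $R$. By \cite[Theorem 3.7]{DITW}, gradable NCCRs always descend from a finite cover, and NCCRs ascend when the index is invertible. One would like them to ascend always, so that $\wt S$ could be replaced by $S$. This is false, even if one is free to choose the cover.

\begin{theorem}[Theorem \ref{counter}]\label{intro counter}
Over any algebraically closed field of positive characteristic, there is a three-dimensional complete local normal domain which has an NCCR, but none of whose finite canonical covers has an NCCR given by a gradable module.
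\end{theorem}

The key to Theorem \ref{main}(1) is that $M$ has a finite projective resolution over $\Lambda$, and generically is the simple module over a matrix algebra. Its Hattori--Stallings rank therefore has trace $1$, and no division by $\rk M$ is needed. The same trace, applied to \v{C}ech complexes, gives the following.

\begin{theorem}[Theorem \ref{split}]
If $R$ has an NCR, then $R\to\RG(Y,\cO_Y)$ splits in the derived category $D(R)$, for every integral scheme $Y$ proper and birational over $R$.
\end{theorem}

For regular $R$ this is known, by the trace on a perfect complex; see \cite[Lemma 2.4]{DLMV} and \cite{MMRS}. Our argument is a noncommutative version of that one. Twisting it by $\omega_R$ yields the log terminal property, with no use of resolution of singularities or vanishing theorems.

\subsection{Applications}
Stafford and Van den Bergh \cite{SV} proved that in characteristic zero the centre of a non-singular affine order has rational singularities. Whether an NCR suffices is asked in \cite[Question 3.1]{DITV}, following \cite[Question 5.2]{SV}. It is settled in \cite{DITV} for surfaces and for certain cones. We answer it in general.

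\begin{corollary}\label{rational}
Let $R$ be a normal domain of finite type over an algebraically closed field of characteristic zero. If some faithful module-finite $R$-algebra has finite global dimension, then $R$ has rational singularities. The same holds if $R$ has an NCR.
\end{corollary}

Our second application shows that in dimension two, the necessary condition in Theorem \ref{main}(1a) is sufficient. A complete local ring is \emph{CM-finite} if it has only finitely many indecomposable CM modules up to isomorphism.

\begin{theorem}\label{surface}
Let $R$ be a two-dimensional complete local normal domain, of any characteristic and with any residue field. The following are equivalent.
\begin{enumerate}
\item $R$ is CM-finite.
\item $R$ has an NCCR.
\item $R$ is log terminal.
\end{enumerate}
\end{theorem}

In equal characteristic zero this amounts to the theorem of Auslander \cite{A} and Esnault \cite{E}, extended to arbitrary residue fields by Tomonaga \cite{Tom}. Over algebraically closed fields of positive characteristic, CM-finiteness was known for rational double points \cite{AV} and for $F$-regular singularities \cite{LY}.

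\subsection{Notation}
Maps are composed from right to left, so that $M$ is a left $\End_R(M)$-module. Grading shifts are written $X\sh{g}$. The fraction field of $R$ is $K$, and $X_K=X\otimes_RK$. A Weil divisor $D$ defines a fractional ideal $R(D)\subset K$, and for $X\in\refl R$ we put $X(D)=(R(D)X)^{**}\subset X_K$.

A \emph{canonical module} is a finitely generated module whose localization at each prime $\pp$ is the lowest nonzero cohomology of a dualizing complex of $R_\pp$. For CM rings this is the usual notion. We write $\omega_R=R(K_R)$. A $\Q$-Gorenstein ring $R$ is \emph{log terminal} if all coefficients of $K_Y-f^*K_R$ exceed $-1$, for every proper birational $f\colon Y\to\Spec R$ with $Y$ normal and integral.

\section{Traces and covers}

Sections \ref{sec trace} and \ref{sec split} develop the trace maps, and do not use a canonical module. Section \ref{sec cover} describes the graded reflexive modules over $\wt S$.

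\subsection{Traces}\label{sec trace}
Let $0\neq M\in\refl R$ and $\Lambda=\End_R(M)\subset\Lambda_K=\End_K(M_K)$. Write $\tr\colon\Lambda_K\to K$ for the matrix trace. We call $M$ \emph{$D$-invariant} if $\add M(D)=\add M$.

\begin{lemma}\label{twists}
Let $D$ and $D'$ be Weil divisors.
\begin{enumerate}
\item $\Lambda(D)=\Hom_R(M(D'),M(D+D'))$ and $\tr\Lambda(D)\subset R(D)$.
\item If $M$ is $D$-invariant, then for all $i,j\in\Z$,
\[
\Lambda(iD)\Lambda(jD)=\Lambda((i+j)D),\qquad\Lambda(iD)M(jD)=M((i+j)D).
\]
In particular each $\Lambda(iD)$ is an invertible bimodule, and so is projective on both sides.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) All the modules are reflexive, so it is enough to check at primes of height one. There $M$ is free and the divisors are principal.\\
(2) The identity of $M$ factors through a sum of copies of $M(-iD)$. Hence $1\in\Lambda(iD)\Lambda(-iD)$ for every $i$, and the equalities follow from the evident inclusions.
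\end{proof}

Call a module-finite $R$-algebra \emph{regular} if its localizations at all primes of $R$ have finite global dimension. Every finitely generated module over it has finite projective dimension, because the loci where the successive syzygies are projective form an increasing open cover of $\Spec R$.

\begin{proposition}\label{coprime}
Suppose that $M$ gives an NCR.
\begin{enumerate}
\item The ranks of the modules in $\add M$ have greatest common divisor $1$.
\item For every $D$, the $R$-module $R(D)$ is a direct summand of $\Lambda(D)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The $\Lambda$-module $M$ has a finite projective resolution, with terms $\Hom_R(X_j,M)$ for some $X_j\in\add M$. Comparing ranks over $R$ gives $\sum_j(-1)^j\rk X_j=1$.\\
(2) Any $X\in\add M$ is the image of an idempotent matrix $(e_{ab})$ over $\Lambda$, and $\sum_a\tr e_{aa}=\rk X$ in $R$. By (1) there is $\lambda\in\Lambda$ with $\tr\lambda=1$. Then $x\mapsto x\lambda$ is a section of $\tr\colon\Lambda(D)\to R(D)$.
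\end{proof}

\subsection{Application to birational morphisms}\label{sec split}
Fix a proper birational morphism $f\colon Y\to\Spec R$ with $Y$ integral. We regard $K$-vector spaces as constant sheaves on $Y$.

\begin{lemma}\label{trace lemma}
Let $\Lambda$ be a regular $R$-algebra, $V$ a finitely generated projective $\Lambda_K$-module, and $c=\dim_K\End_{\Lambda_K}(V)$. Let $\tr_V\colon\Lambda_K\to K$ be the trace of the action on $V$. Suppose given
\begin{itemize}
\item an invertible $R$-central $\Lambda$-bimodule $\Omega$ with an identification $\Omega_K=\Lambda_K$ of bimodules, and a fractional ideal $I$ with $\tr_V(\Omega)\subset I$;
\item a coherent sheaf $\cL\subset K$ with $I\subset\Gamma(Y,\cL)$;
\item a coherent sheaf $\cF\subset V$ which spans $V$ and satisfies $\Lambda\cF\subset\cF$ and $\cL\cF\subset\Omega\cF$.
\end{itemize}
Then multiplication by $c$ on $I$ factors in $D(R)$ through the natural map $I\to\RG(Y,\cL)$.
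\end{lemma}
\begin{proof}
Let $C(-)$ be the ordered \v{C}ech complex of a finite affine open cover of $Y$. Since $f$ is proper, $C(\cF)$ is a bounded complex of $\Lambda$-modules with finitely generated cohomology. By regularity there is a quasi-isomorphism $\varepsilon\colon P\to C(\cF)$, where $P$ is a bounded complex of finitely generated projective $\Lambda$-modules. As $\Omega$ is flat, $C(\Omega\cF)=\Omega\otimes_\Lambda C(\cF)$. The cup product $C(\cL)\otimes_RC(\cF)\to C(\Omega\cF)$ is $\Lambda$-linear. Together with $\varepsilon$, it gives maps of complexes
\begin{equation}\label{roof}
C(\cL)\longrightarrow\Hom_\Lambda(P,\Omega\otimes_\Lambda C(\cF))\longleftarrow\Hom_\Lambda(P,\Omega\otimes_\Lambda P),
\end{equation}
the second of which is a quasi-isomorphism.

Let $Q$ be a finitely generated projective $\Lambda$-module. A map $g\colon Q\to\Omega\otimes_\Lambda Q$ induces an endomorphism of $Q_K$, and hence of the vector space $\Hom_{\Lambda_K}(Q_K,V)$. Let $\theta(g)\in K$ be the trace of the latter. Extending $g$ by zero to a free module gives a matrix $(g_{ab})$ over $\Omega$, and $\theta(g)=\sum_a\tr_V(g_{aa})\in I$. The alternating trace of a null-homotopic endomorphism of a finite complex of vector spaces is zero. So $(g^j)_j\mapsto\sum_j(-1)^j\theta(g^j)$, in degree zero, defines a map of complexes
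\[
\Hom_\Lambda(P,\Omega\otimes_\Lambda P)\longrightarrow I.
\]

Composing with \eqref{roof} gives a morphism $\RG(Y,\cL)\to I$ in $D(R)$. The resulting endomorphism of the torsion-free module $I$ can be computed after tensoring with $K$. Then $x\in I$ goes to the class of $x\cdot\mathrm{id}_{P_K}$, and so to $x$ times the Euler characteristic of $\Hom_{\Lambda_K}(P_K,V)$. Since $P_K$ is quasi-isomorphic to the projective module $V$, this equals $cx$.
\end{proof}

\begin{theorem}\label{split}
With $f$ as above, the following hold.
\begin{enumerate}
\item Let $\Lambda$ be a regular $R$-algebra with $\Lambda_K\ne0$. If $\Lambda_K$ is a full matrix algebra over $K$, or if $\Q\subset R$, then $R\to\RG(Y,\cO_Y)$ has a left inverse in $D(R)$.
\item Let $Y$ be normal and $D$ a $\Q$-Cartier Weil divisor on $\Spec R$. If a $D$-invariant module $M$ gives an NCR, then $R(D)\to\RG(Y,\cO_Y(\fl{f^*D}))$ has a left inverse in $D(R)$.
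\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $V$ be the simple $\Lambda_K$-module in the first case, and $V=\Lambda_K$ in the second. In both cases $c$ is a unit of $R$. Elements of $\Lambda$ are integral over the normal domain $R$, so $\tr_V(\Lambda)\subset R$. Apply Lemma \ref{trace lemma} with $\Omega=\Lambda$, $I=R$, $\cL=\cO_Y$ and $\cF=\cO_YF$, where $F$ is a finitely generated $\Lambda$-submodule spanning $V$.\\
(2) Put $\Lambda=\End_R(M)$, $V=M_K$, $\Omega=\Lambda(D)$, $I=R(D)$ and $\cL=\cO_Y(\fl{f^*D})$. Then $c=1$. Choose $n>0$ with $nD$ Cartier, and set
\[
\cF=\sum_{i=0}^{n-1}\cL^i\,M(-iD)\subset V.
\]
Since $\cL^n\subset\cO_YR(nD)$, we have $\cL^nM(-nD)\subset\cO_YM$. By Lemma \ref{twists}, $\Lambda\cF\subset\cF$ and $\Lambda(-D)\cL\cF\subset\cF$. Multiplying by $\Lambda(D)$ gives $\cL\cF\subset\Omega\cF$, so Lemma \ref{trace lemma} applies.
\end{proof}

\subsection{The $\Z$-graded canonical cover}\label{sec cover}
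Suppose that $R$ has a canonical module, and that $nK_R$ is Cartier for some $n>0$. For $X\in\refl R$ put
\[
\wt X=\bigoplus_{i\in\Z}X(iK_R)\,t^i\subset X_K[t^{\pm1}].
\]
Thus $\wt R=\wt S$. Let $B=\bigoplus_{i\in n\Z}\wt S_i$. Locally on $\Spec R$, this is a Laurent polynomial ring in one variable.

\begin{proposition}\label{cover}
In this setting, the following hold.
\begin{enumerate}
\item $\wt S$ is a noetherian normal domain, finite over $B$.
\item $X\mapsto\wt X$ is an equivalence from $\refl R$ to the category of graded reflexive $\wt S$-modules. It sends $X(K_R)$ to $\wt X\sh1$. If $\Lambda=\End_R(X)$, then $\End_{\wt S}(\wt X)=\wt\Lambda$.
\item $\wt X\in\CM\wt S$ if and only if $X(iK_R)\in\CM R$ for all $i$.
\item If $\wt S$ is CM, then it is Gorenstein.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) As a $B$-module,
\begin{equation}\label{over B}
\wt X\cong\bigoplus_{0\le i<n}X(iK_R)\otimes_RB,
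\end{equation}
which gives finiteness. Let $\pp$ range over the primes of $R$ of height at most one. Then $\wt S_\pp=R_\pp[s^{\pm1}]$ with $\deg s=1$, so $\wt S=\bigcap_\pp\wt S_\pp$ is normal.\\
(2) Since $B$ is normal, contraction of primes from $\wt S$ to $B$ preserves heights. Since $B$ is flat over $R$, each height one prime of $\wt S$ lies over one of the above $\pp$. If $N$ is a finitely generated torsion-free graded $\wt S$-module, then $N_\pp=(N_0)_\pp[s^{\pm1}]$ is free. Hence $N^{**}=\bigcap_\pp N_\pp$, and $N$ is reflexive exactly when $N_0\in\refl R$ and $N=\wt{N_0}$. Maps between degree zero parts extend uniquely, and the last claim follows from Lemma \ref{twists}(1).\\
(3) Heights being preserved, $\wt X$ is CM over $\wt S$ if and only if it is CM over $B$. Now use \eqref{over B}, noting that $B$ is smooth and faithfully flat over $R$.\\
(4) By (3), $R$ is CM. So $\Hom_B(\wt S,\omega_R\otimes_RB)$ is a canonical module of $\wt S$. It is graded and reflexive with degree zero part $\omega_R$. By (2) it is isomorphic to $\wt S\sh1$.
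\end{proof}

The algebra $\wt\Lambda$ is a $\Z$-graded form of the cyclic cover of an order used in \cite{SV,IY}. Compare also the untwisting of twisted Calabi--Yau algebras in \cite{GK}.

\section{NCCRs and Log Terminal Rings}

We prove Theorem \ref{main} in Sections \ref{sec nec} and \ref{sec bij}, and Theorem \ref{intro counter} in Section \ref{sec counter}. The applications are in Section \ref{sec app}.

\subsection{Necessary conditions}\label{sec nec}
We use two facts from \cite{DITW}, both valid in any characteristic for a CM normal domain with a canonical module. A module giving an NCCR is $K_R$-invariant \cite[Proposition 3.4]{DITW}. A finite canonical cover is Gorenstein as soon as it is a CM $R$-module \cite[Proposition 2.15]{DITW}.

\begin{theorem}\label{necessary}
Suppose that $M$ gives an NCCR $\Lambda$ of $R$. Then $R$ is CM. If $R$ has a canonical module, then $M$ is $K_R$-invariant and the following hold.
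\begin{enumerate}
\item $R$ is $\Q$-Gorenstein. If $R$ is local, its index is the order of the permutation of the simple $\Lambda$-modules induced by $\Lambda(K_R)\otimes_\Lambda-$.
\item $\omega_R^i\in\CM R$ for all $i$, and $\wt S$ and all Zariski local canonical covers are Gorenstein.
\item $R$ is log terminal.
\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition \ref{coprime}(2), $R$ is a summand of $\Lambda$, and so is CM. Hence $M$ is $K_R$-invariant.\\
(1) We refine the determinant argument of \cite{DITW}. Cartier loci are open, so we may assume that $R$ is local. Let $a$ be the order of the permutation. Finitely generated projective modules over the semilocal ring $\Lambda$ are determined by their tops, so $\Lambda(aK_R)\otimes_\Lambda-$ fixes each of them up to isomorphism. For $X\in\add M$ it sends $\Hom_R(X,M)$ to $\Hom_R(X(-aK_R),M)$. Thus $X(-aK_R)\cong X$, and taking determinants gives $(\rk X)\,aK_R\sim0$. By Proposition \ref{coprime}(1), $aK_R\sim0$. Conversely, $nK_R\sim0$ clearly implies $a\mid n$.\\
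(2) By Proposition \ref{coprime}(2), $\omega_R^i$ is a summand of $\Lambda(iK_R)$. This is a projective $\Lambda$-module, and so is CM. The rest follows from Proposition \ref{cover} and the second fact quoted above.\\
(3) We may assume that $R$ is local, so that $\omega_R$ is a dualizing complex. Let $f\colon Y\to\Spec R$ be proper and birational with $Y$ normal and integral, and put $\cL=\cO_Y(\fl{f^*K_R})$. Theorem \ref{split}(2) gives a morphism $\RG(Y,\cL)\to\omega_R$ which generically is the identity of $K$. By Grothendieck duality it corresponds to a morphism $\cL\to f^!\omega_R$. The dualizing complex $f^!\omega_R$ has no cohomology in negative degrees, and its cohomology in degree zero is $\cO_Y(K_Y)\subset K$. We obtain a map $\cL\to\cO_Y(K_Y)$ which generically is the identity. Hence $K_Y\ge\fl{f^*K_R}$, as required.
\end{proof}

\subsection{Ascent and descent}\label{sec bij}
Together with Theorem \ref{necessary}, the next result completes the proof of Theorem \ref{main}.

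\begin{theorem}\label{bijection}
Let $R$ be $\Q$-Gorenstein.
\begin{enumerate}
\item A $K_R$-invariant module $M$ gives an NCCR of $R$ if and only if $\wt M$ gives an NCCR of $\wt S$.
\item $M\mapsto\wt M$ induces a bijection $\NCCR R\simeq\NCCR_\Z\wt S$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Both conditions are local on $\Spec R$, so let $(R,\mm)$ be local of dimension $d$. Put $\Lambda=\End_R(M)$. By Lemma \ref{twists}, $\wt\Lambda_i\wt\Lambda_j=\wt\Lambda_{i+j}$, and each $\wt\Lambda_i$ is projective over $\Lambda$ on both sides. By Proposition \ref{cover}(3), $\Lambda\in\CM R$ if and only if $\wt\Lambda\in\CM\wt S$.

Suppose that $M$ gives an NCCR, and let $X$ be a $\wt\Lambda$-module. The action maps $\wt\Lambda_i\otimes_\Lambda X\to X$ are bijective. They identify $\wt\Lambda\otimes_\Lambda X$ with $X[y^{\pm1}]$, on which $\lambda\in\wt\Lambda_j$ acts by $xy^i\mapsto(\lambda x)y^{i+j}$. This module has projective dimension at most $d$, and $y-1$ is an injective endomorphism of it with cokernel $X$. So $\gl\wt\Lambda\le d+1$. By Theorem \ref{necessary}, $\wt S$ is Gorenstein. Over a Gorenstein normal domain, an NCR whose endomorphism ring is CM is an NCCR (see \cite{V} or \cite[\S3.2]{DITW}). Thus $\wt M$ gives an NCCR.

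Conversely, suppose that $\wt M$ gives an NCCR. For finitely generated $\Lambda$-modules $X$ and $X'$, the $B$-module
\[
\Ext^j_{\wt\Lambda}(\wt\Lambda\otimes_\Lambda X,\wt\Lambda\otimes_\Lambda X')=\Ext^j_\Lambda(X,\wt\Lambda\otimes_\Lambda X')
\]
has $\Ext^j_\Lambda(X,X')\otimes_RB$ as a summand. All primes of $\wt S$ over $\mm B$ have height $d$, so for $j>d$ the displayed module vanishes after localizing at $\mm B$. As $B_{\mm B}$ is faithfully flat over $R$, we get $\gl\Lambda\le d$. Equality holds, because the quotient of $\Lambda$ by a system of parameters of $R$ has projective dimension $d$.\\
(2) The map is defined by (1) and Theorem \ref{necessary}. A gradable reflexive $\wt S$-module has the form $\wt X$. Let $n$ be the index and $M=\bigoplus_{i=0}^{n-1}X(iK_R)$. Then $M$ is $K_R$-invariant and $\add\wt M=\add\wt X$, so (1) gives surjectivity.

Suppose that $M$ and $M'$ give NCCRs with $\add\wt M=\add\wt{M'}$. Factor the identity of $\wt{M'}$ through a sum of copies of $\wt M$, and take homogeneous components. This makes $\wt{M'}$ a graded summand of a finite sum of shifts of $\wt M$. Passing to degree zero and using $K_R$-invariance gives $M'\in\add M$. By symmetry $\add M=\add M'$.
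\end{proof}

\begin{remark}
The $\Q$-Gorenstein condition in Theorem \ref{main}(2) is not redundant. For the invariants of a one-dimensional torus acting with weights $(2,1,-1,-1)$, the ring $\wt S$ is the polynomial ring, whereas $R$ has no NCCR \cite[\S3.3]{DITW}.
\end{remark}

\subsection{Finite covers in positive characteristic}\label{sec counter}
Let $k$ be algebraically closed of characteristic $p>0$, and fix $m\ge2$ prime to $p$. Grade the normal domain
\[
T=k[[u,v,z,w]]/(uv-z^p+w^p)
\]
by $G=\Z_{2m}\times\Z_p$, with
\[
\deg z=(1,0),\quad\deg w=(1,1),\quad\deg u=(0,1),\quad\deg v=(p,-1).
\]
In this subsection $R=T_0$. It is a complete local CM normal domain of dimension three.

Any two variables generate an ideal of height two in $T$, and the degrees of any three generate $G$. Hence, for each height one prime $\pp$ of $R$, the ring $T_\pp$ has a unit of every degree. So $T_h=\Hom_R(T_g,T_{g+h})$ for all $g,h\in G$. By \cite[Proposition 2.10]{DITW}, the functor $(-)_0$ is an equivalence from graded reflexive $T$-modules to $\refl R$.

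The graded canonical module of $T$ is $T\sh{-\kappa}$, where $\kappa=\deg zw=(2,1)$. Thus $\omega_R=T_{-\kappa}$, and twisting by $K_R$ corresponds to $\sh{-\kappa}$. All homogeneous units of $T$ have degree zero, so the index of $R$ is the order $n=mp$ of $\kappa$.

The \emph{parity} of $(a,b)\in G$ is that of $a$, so the even elements are the multiples of $\kappa$. A map has parity $j$ if the degrees of all its homogeneous components do. A graded module is \emph{even} if it is generated in even degrees.

We first work over the curve $C=T/(u,v)=k[[z,w]]/(z^p-w^p)$, with maximal ideal $\mm$. Put $\sigma=w/z$ and
\[
\ol C=C[\sigma]=\bigl(k[\sigma]/(\sigma^p-1)\bigr)[[z]].
\]
Then $\mm^j\subset z^j\ol C$, with equality for $j\ge p-1$. Let $\cU$ be the additive closure of all shifts of $C$ and of the even modules among the shifts of the $\mm^j$ with $j\ge1$. It has finitely many indecomposable objects, and is stable under $\sh\kappa$. This choice is modelled on the tilting objects of \cite{BIY}. We write $\Hom_G$ and $\Ext_G$ for Hom and Ext in categories of graded modules.

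\begin{proposition}\label{CT}
A graded CM $C$-module $X$ lies in $\cU$ if and only if $\Ext^1_G(X,\cU)=0$.
\end{proposition}
\begin{proof}
We may assume that $X$ has no free summand. Since $\Ext_C^1(X,C)=0$, the vanishing says that for each $j\ge1$, every map $X\to C/\mm^j$ of parity $j$ lifts to $C$. For $j=1$ this forces $X$ to be even.

Let $X$ be any even CM module. The image of a map of parity $j$ is generated by series whose terms have total degree congruent to $j$ modulo $2$. By successively subtracting lifts of lowest order terms, the vanishing is equivalent to the following condition.
\begin{equation}\label{lift}
\text{For all $j\ge0$, every map $X\to\mm^j/\mm^{j+2}$ of parity $j$ lifts to $\mm^j$.}
\end{equation}

Let $W$ be the kernel of $(kz\oplus kw)\otimes_kX/\mm X\to\mm X/\mm^2X$. On $\PP^1=\operatorname{Proj}k[z,w]$, define a globally generated $G$-graded sheaf
\[
\cF_X=\operatorname{coker}\bigl(W\otimes_k\cO(-1)\to X/\mm X\otimes_k\cO\bigr).
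\]
Let $\Sigma\subset\PP^1$ be the divisor $z^p=w^p$. Put $\cG_j=\cO(j)$ for $0\le j\le p-2$, and $\cG_j=\cO_\Sigma(j)$ for $j\ge p-1$. Then $H^0(\cG_j)=\mm^j/\mm^{j+1}$ and $H^0(\cG_j(1))=\mm^{j+1}/\mm^{j+2}$. It follows that the maps in \eqref{lift} are precisely the morphisms $\cF_X\to\cG_j$. Moreover $\cG_j$ is presented by the linear relations among its global sections, so $\cF_X$ is a shift of $\cG_j$ when $X$ is a shift of $\mm^j$.

A nonzero morphism $\cG_i\to\cG_j$ is multiplication by a form of degree $j-i$ if $j\le p-2$, and by an element of $z^{j-i}k[\sigma]$ if $j\ge p-1$. In both cases the same element multiplies $\mm^i$ into $\mm^j$. So the even modules in $\cU$ satisfy \eqref{lift}, and $\Ext^1_G(\cU,\cU)=0$.

Conversely, let $X$ be even and satisfy \eqref{lift}. The sheaf $\cF_X$ is the direct sum of a torsion sheaf and line bundles $\cO(i)$ with $i\ge0$. The decomposition can be chosen graded: if the identity of $\cO(i)$ factors through a graded sheaf, then some pair of homogeneous components of the two factors has nonzero composite. Write $\cF_X=\cF'\oplus\cF''$, where $\cF'$ collects the line bundles with $i\le p-2$. The map
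\begin{equation}\label{reflect}
\cF_X\longrightarrow\cF'\oplus\cF''|_\Sigma
\end{equation}
induces a bijection on $\Hom(-,\cG_j)$ for every $j$. Graded modules over $k[\sigma]/(\sigma^p-1)$ are free, so the target is a sum of shifts of the sheaves $\cG_j$. By \eqref{lift}, the map \eqref{reflect} is induced by a degree zero map $\varphi\colon X\to U$ with $U\in\cU$ even.

Filter $\Hom_C(X,C)$ by the submodules $\Hom_C(X,\mm^j)$. This filtration is complete and separated. By parity and \eqref{lift}, its $j$th quotient is $\Hom(\cF_X,\cG_j)$. The same holds for $U$. Hence $\Hom_C(\varphi,C)$ is bijective. As CM $C$-modules are reflexive, $\varphi$ is an isomorphism.
\end{proof}

For finite length modules over a $k$-algebra of finite global dimension, we write $\chi(-,-)=\sum_i(-1)^i\dim_k\Ext^i(-,-)$.

\begin{proposition}\label{simple}
$R$ has an NCCR $\Lambda=\End_R(M)$ with a simple module $L$ such that $\Lambda(mK_R)\otimes_\Lambda L\cong L$ and $\chi_\Lambda(L,L)=1$.
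\end{proposition}
\begin{proof}
By Kn\"orrer periodicity (\cite{Kn}, and \cite{So} in arbitrary characteristic), tensoring matrix factorizations with $(u,v)$ gives a triangle equivalence $\Phi$ between the stable categories of CM modules over $C$ and over $T$. The construction is homogeneous, so it is also fully faithful on the graded stable categories. It is dense there too. Indeed, let $Z$ be a graded CM $T$-module, and ignoring gradings write $Z\cong\Phi X$. Then $Z/(u,v)Z$ is stably the sum of $X$ and its syzygy, so $Z$ is a stable summand of $\Phi(Z/(u,v)Z)$. Taking homogeneous components makes $Z$ a graded stable summand of a sum of shifts of this module. Density now follows from the Krull--Schmidt property.

Apply $\Phi$ to $\cU$, adjoin all graded free $T$-modules, and apply the exact duality $\Hom_T(-,T)$. By Proposition \ref{CT} we obtain $\add N$, where $N$ is a graded CM generator with
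\[
\add N=\{Z\text{ graded CM}\mid\Ext^1_G(N,Z)=0\}.
\]
Put $M=N_0$, so that $\Lambda=\End_R(M)=\Hom_G(N,N)$. Take an exact sequence $0\to N'\to F\to N\to0$ with $F$ graded free. It stays exact under $\Hom_G(-,N)$, and $\Hom_G(N',N)$ has depth at least two. By the depth lemma, $\Lambda$ is CM.

A second syzygy of a finitely generated right $\Lambda$-module has the form $\Hom_G(N,Z)$, where $Z$ has depth at least two. A right $\add N$-approximation of $Z$ is surjective. Its kernel $Z'$ is CM with $\Ext^1_G(N,Z')=0$, so $Z'\in\add N$. Hence $\gl\Lambda=3$. For a CM algebra over a CM ring with a canonical module, the global dimension condition need only be checked at maximal ideals \cite[Proposition 2.17]{IW1}. So $\Lambda$ is an NCCR.

The graded module $\ol C\in\cU$ is indecomposable and not free. Let $L$ be the corresponding simple $\Lambda$-module, and put $L_i=\Lambda(iK_R)\otimes_\Lambda L$. The homogeneous units of $\ol C$ have degrees $0\times\Z_p=\Z m\kappa$. Hence $L_i\cong L$ if and only if $m\mid i$.

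A non-isomorphism between two of the modules $\ol C\sh{i\kappa}$ is multiplication by $z^2x$ for some homogeneous $x\in\ol C$. Omitting shifts, it factors in $\cU$ as
\[
\ol C\xrightarrow{\ z^px\ }\mm^{p-2}\xrightarrow{\ z^{2-p}\ }\ol C.
\]
The middle term has $p-1$ generators while $\ol C$ needs $p$, so no shift of $\ol C$ is a summand of it. Thus the quiver of $\Lambda$ has no arrows between the vertices $L_i$, that is, $\Ext^1_\Lambda(L,L_i)=0$ for all $i$.

Finally, $\Lambda(K_R)\cong\Hom_R(\Lambda,\omega_R)$. By Serre duality for finite length modules \cite[\S3]{IR}, $\Ext^{3-j}_\Lambda(L,L)$ is dual to $\Ext^j_\Lambda(L,L_1)$. The latter vanishes for $j=1$, and also for $j=0$ since $m\ge2$. So $\chi_\Lambda(L,L)=1$.
\end{proof}

\begin{theorem}\label{counter}
The ring $R$ has an NCCR, but no finite canonical cover $S$ of $R$ has an NCCR given by a $\Z_n$-gradable module.
\end{theorem}
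\begin{proof}
Take $M$, $\Lambda$ and $L$ as in Proposition \ref{simple}. Let $S$ be any finite canonical cover, and put
\[
\Gamma=\End_S((S\otimes_RM)^{**})=\bigoplus_{i\in\Z_n}\Gamma_i.
\]
Here $\Gamma_i\cong\Lambda(iK_R)$ and $\Gamma_i\Gamma_j=\Gamma_{i+j}$.

We first show that $\gl\Gamma=\infty$. Suppose not. The subring $\Delta=\bigoplus_{m\mid i}\Gamma_i$ is a bimodule summand of $\Gamma$, and $\Gamma$ is projective over $\Delta$ on both sides. So $\gl\Delta<\infty$. The module $X=\Delta\otimes_\Lambda L$ restricts to $L^{\oplus p}$ over $\Lambda$. Hence $A=\End_\Delta(X)=\Hom_\Lambda(L,X)$ is graded by $\Z_p$ with one-dimensional components. Its nonzero homogeneous elements are units, since $X$ is simple as a graded module. Therefore
\[
A\cong k[x]/(x^p-1)\cong k[y]/(y^p).
\]
Evaluation gives $X\cong A\otimes_kL$, so $X$ is free over $A$. Thus $X$ has a filtration with $p$ factors, all isomorphic to $X'=X/yX$. This gives
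\[
p=\chi_\Lambda(L,X)=\chi_\Delta(X,X)=p^2\chi_\Delta(X',X'),
\]
which is impossible.

Now suppose that a graded module $N'$ gives an NCCR of $S$. By \cite[Theorem 3.7(1)]{DITW}, its underlying $R$-module $M'$ gives an NCCR of $R$. Since $(S\otimes_RM')^{**}\cong\bigoplus_iN'\sh i$, the endomorphism ring $\Gamma'$ of this module has finite global dimension. As $\dim R=3$, the module $H=\Hom_R(M,M')$ is a tilting right $\Lambda$-module of projective dimension at most one \cite[Theorem 1.7]{IW2}. As a right $\Lambda$-module,
\[
H\otimes_\Lambda\Gamma=\bigoplus_{0\le i<n}\Hom_R(M,M'(iK_R))
\]
lies in $\add H$, because $M'$ is $K_R$-invariant. By adjunction, $H\otimes_\Lambda\Gamma$ has no self-extensions over $\Gamma$, and its endomorphism ring is $\Hom_\Lambda(H,H\otimes_\Lambda\Gamma)=\Gamma'$. The other tilting axioms are preserved by the exact functor $-\otimes_\Lambda\Gamma$. So $H\otimes_\Lambda\Gamma$ is a tilting module, and $\gl\Gamma\le\gl\Gamma'+1<\infty$. This is a contradiction.
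\end{proof}

\begin{remark}
Theorem \ref{counter} makes no claim about NCCRs of $S$ that are not gradable.
\end{remark}

\subsection{Applications}\label{sec app}

\begin{proof}[Proof of Corollary \ref{rational}]
Let $Y\to\Spec R$ be a resolution. By Theorem \ref{split}(1), the map $R\to\RG(Y,\cO_Y)$ has a left inverse. By Kov\'acs' criterion \cite{Kov}, this implies that $R$ has rational singularities.
\end{proof}

For Theorem \ref{surface}, we restrict reflexive modules to a weighted curve of negative canonical degree. Step 3 below follows the theory of such curves due to Geigle, Lenzing and Reiten \cite{GL,LR}. Step 4 uses elementary transformations in the manner of Langton \cite{La}.

\begin{proof}[Proof of Theorem \ref{surface}]
(1)$\Rightarrow$(2) This is Auslander's argument. If $\add M=\CM R=\refl R$, then $\End_R(M)$ is CM. Its second syzygies have the form $\Hom_R(M,X)$ with $X$ reflexive, and so are projective.\\
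(2)$\Rightarrow$(3) This is Theorem \ref{necessary}.\\
(3)$\Rightarrow$(1) Degrees and dimensions are taken over the residue field of $R$.

\emph{Step 1: extracting a curve.} Take a projective resolution $g\colon Z\to\Spec R$ whose exceptional divisor $\sum E_j$ is nonempty and has simple normal crossings. Write $K_Z+\sum E_j=g^*K_R+\sum a_jE_j$, so that all $a_j>0$. Choose rational numbers $c_j>0$ with $-\sum c_jE_j$ ample. After perturbing, rescaling and reindexing, $c_0=a_0$ and $c_j<a_j$ for $j\ne0$.

The singularity $R$ is rational \cite[Proposition 2.28]{Kol}. So there is a contraction $\rho\colon Z\to Y$ of all $E_j$ with $j\ne0$, where $Y$ is normal, $\Q$-factorial and projective over $R$ \cite[Theorem 27.1, Proposition 17.1]{Li}. Let $E=\rho(E_0)$. Then $-E$ is ample and $(K_Y+E)\cdot E=a_0E^2<0$. The divisor $K_Z+\sum(1-a_j+c_j)E_j$ is anti-ample and pushes forward to $K_Y+E$. By the negativity lemma it is at least $\rho^*(K_Y+E)$, so $(Y,E)$ is purely log terminal. By adjunction \cite[3.35 and 3.36]{Kol}, $E$ is regular and $(K_Y+E)|_E=K_E+\Diff$, where $\Diff$ has coefficients in $[0,1)$.

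\emph{Step 2: the weighted curve.} Choose $K_Y$ so that $E$ is not a component of $K_Y+E$. Let $D$ be a Weil divisor on $Y$ not having $E$ as a component. The sheaf $\cO_Y(D)/\cO_Y(D-E)$ is torsion-free on $E$. It equals $\cO_E(D_E)$ for an integral divisor $D_E\le D|_E$, and we may take $K_E=(K_Y+E)_E$. Dualizing $\cO_Y(D-E)\subset\cO_Y(D)$ into $\omega_Y$ gives
\[
K_E-D_E=(K_Y+E-D)_E\le K_E+\Diff-D|_E.
\]
Hence
\begin{equation}\label{floor}
0\le D|_E-D_E\le\Diff,\qquad\text{and so}\qquad D_E=\fl{D|_E}.
\end{equation}

Let $\cB=\bigoplus_{i\in\Z}\cO_Y(-iE)$, and let $t$ be the section $1$ of $\cB_{-1}$. Choose $\pi\in K$ vanishing to order one along $E$. Put $H=(\operatorname{div}\pi-E)|_E$ and $h=\deg H>0$. By \eqref{floor},
\[
\cA:=\cB/t\cB\cong\bigoplus_{i\in\Z}\cO_E(\fl{iH}).
\]
For a closed point $y\in E$, let $m_y$ be the denominator of the coefficient of $H$ at $y$. The stalk $\cA_y$ is a graded discrete valuation ring with value group $\frac1{m_y}\Z$. So torsion-free coherent graded $\cA$-modules are locally free, and we call them \emph{bundles}. Those of rank one are the modules
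\[
\cA(\Xi)=\bigoplus_i\cO_E(\fl{\Xi+iH}),\qquad\Xi\in\bigoplus_y\tfrac1{m_y}\Z\,y.
\]
Set $\deg\cA(\Xi)=\deg\Xi$, and define the degree of a bundle by its determinant. As on any curve, we get slopes and Harder--Narasimhan filtrations, with extreme slopes $\mu_{\max}$ and $\mu_{\min}$. The shift $\sh1$ raises slopes by $h$.

Let $\Xi_0=K_E+\sum_y(1-1/m_y)y$. Applying \eqref{floor} to the multiples of $\operatorname{div}\pi-E$ gives $\Xi_0\le K_E+\Diff$. So $\delta:=-\deg\Xi_0>0$. For bundles $F$ and $F'$ we have $\Ext^j(F,F')=H^j(E,\sHom_\cA(F,F')_0)$. Moreover $\fl\Xi+\fl{\Xi_0-\Xi}=K_E$ for every $\Xi$ as above. Therefore Serre duality on $E$ shows that $\Ext^1(F,F')$ is dual to $\Hom(F',F\otimes_\cA\cA(\Xi_0))$. In particular
\begin{equation}\label{vanish}
\Ext^1(F,F')=0\quad\text{if}\quad\mu_{\min}(F')>\mu_{\max}(F)-\delta.
\end{equation}

\emph{Step 3: only finitely many indecomposable bundles have slope in $[0,h)$.} By \eqref{vanish}, Harder--Narasimhan filtrations split, and so do Jordan--H\"older filtrations of semistable bundles. Thus indecomposable bundles are stable. Let $F_1,\dots,F_r$ be pairwise non-isomorphic stable bundles, ordered by slope, whose slopes differ by less than $\delta$. By \eqref{vanish}, $\chi(F_a,F_b)=\dim\Hom(F_a,F_b)$. This matrix is triangular with nonzero diagonal, so it has rank $r$.

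On the other hand, every bundle is filtered by bundles of rank one, and
\[
\chi(\cA(\Xi),\cA(\Xi'))=\chi(\cO_E)+\deg\Xi'-\deg\Xi-\deg\{\Xi'-\Xi\},
\]
where $\{-\}$ is the fractional part. The last term depends only on the classes of $\Xi$ and $\Xi'$ modulo integral divisors, and there are finitely many such classes. So the bilinear form $\chi$ has finite rank, which bounds $r$. Covering $[0,h)$ by finitely many short intervals proves the claim.

\emph{Step 4: choosing a lattice.} Identify $Y\setminus E$ with the punctured spectrum of $R$, and let $0\ne M\in\refl R$. A \emph{lattice} for $M$ is a locally free graded $\cB$-module $\cP$ of finite rank with $\Gamma(Y\setminus E,\cP_0)\cong M$. We write $\ol\cP=\cP/t\cP$. Shifts of lattices are lattices.

To construct one, extend $M$ to a reflexive sheaf $\mathcal M$ on $Y$, and put $\cP=\bigoplus_i\mathcal M(-iE)$, with reflexive twists. Then $t$ is a nonzerodivisor on $\cP$ and $\ol\cP$ is a bundle. All closed points of $Y$ lie on $E$, so $\cP$ is locally free by the graded Nakayama lemma.

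Suppose that $\mu_{\max}(\ol\cP)-\mu_{\min}(\ol\cP)>h$. Let $0\to F'\to\ol\cP\to F''\to0$ be exact, where $F''$ is the Harder--Narasimhan quotient of least slope. The kernel $\cP'$ of $\cP\to F''$ is again a lattice, and there is an exact sequence
\[
0\to F''\sh1\to\ol{\cP'}\to F'\to0.
\]
Replacing $\cP$ by $\cP'$ strictly increases $\mu_{\min}$ and does not increase $\mu_{\max}$. Slopes of bundles of bounded rank form a discrete set, so the process stops. Thus $M$ has a lattice with $\mu_{\max}(\ol\cP)-\mu_{\min}(\ol\cP)\le h$.

\emph{Step 5: lifting morphisms.} Let $\cP$ and $\cP'$ be lattices, for possibly different modules, such that all Harder--Narasimhan slopes of $\ol\cP$ and $\ol{\cP'}$ lie in one closed interval of length $h$. Put $\cH=\sHom_\cB(\cP,\cP')$. For $j\ge1$, \eqref{vanish} gives
\[
H^1(Y,\cH_j/t\cH_{j+1})=\Ext^1(\ol\cP,\ol{\cP'}\sh j)=0.
\]
As $-E$ is ample, $H^1(Y,\cH_j)=0$ for large $j$. Descending induction gives $H^1(Y,\cH_1)=0$. Therefore
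\begin{equation}\label{onto}
\Hom(\cP,\cP')\longrightarrow\Hom(\ol\cP,\ol{\cP'})\quad\text{is surjective.}
\end{equation}

Let $M$ be indecomposable, with a lattice $\cP$ as in Step 4. The finite $R$-algebra $\End(\cP)\subset\End_R(M)$ has no nontrivial idempotents, so it is local because $R$ is complete. By \eqref{onto}, $\End(\ol\cP)$ is local. Hence $\ol\cP$ is indecomposable, and after a shift its slope lies in $[0,h)$. If two indecomposable modules give isomorphic bundles in this way, the isomorphism lifts to the lattices by \eqref{onto}. The lift is an isomorphism by Nakayama's lemma, so the two modules are isomorphic. By Step 3, $R$ is CM-finite.
\end{proof}

\end{document}
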